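\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
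\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\title[Three commuting matrices]{Three commuting $n\times n$ matrices generate
an algebra of dimension at most $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{15A27, 13E10, 13B22, 14C05}

\begin{document}

\begin{abstract}
We solve the Gerstenhaber problem: over any field, three pairwise commuting
$n\times n$ matrices generate an algebra of dimension at most $n$. The best
previous general bound was $2n-2$. The proof replaces the variety of commuting
triples, which is reducible for large $n$, by an irreducible space of
presentations. There the inequality says that certain rational functions are
integral, and this can be checked in codimension one. The same method shows that
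the centralizer of three commuting matrices has dimension at least $n$, and that
every tangent space to the Hilbert scheme of $n$ points in $\bA^3$ has dimension
at least $3n$. We also obtain the sharp bound for $q$-commuting triples at roots
of unity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and previous results}
Let $k$ be a field. All algebras are unital. By the Cayley--Hamilton theorem, one
$n\times n$ matrix generates an algebra of dimension at most $n$. Gerstenhaber
\cite{Ger} proved the same bound for two commuting matrices. It follows from the
irreducibility of the variety of commuting pairs, first proved by Motzkin and
Taussky \cite{MT}. The bound fails for four commuting matrices: the matrix units
$E_{13},E_{14},E_{23},E_{24}\in\Mat_4(k)$ generate an algebra of dimension $5$.
The case of three matrices, left open since 1961, is known as the
\emph{Gerstenhaber problem}; see \cite{Ber,HOM,RS}. It is the basic question
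about the next case after the plane in the study of module varieties of affine
spaces and quantum affine spaces. Chen and Lu \cite{CL} determined the components
of the module varieties of the quantum plane and proposed the study of
$q$-commuting tuples of greater length.

The following was known.
\begin{itemize}
\item In characteristic zero the variety of commuting triples is irreducible for
$n\le 10$ (\v{S}ivic \cite{Siv}; the case $n=11$ is reported in \cite{Jel}). This
gives the bound for those $n$. The variety is reducible for $n\ge29$
\cite{Gur,HO,Jel}, so this approach cannot work in general.
\item The bound holds for several special classes of triples; see Rajchgot and
Satriano \cite{RS}, Cherny, Satriano and Song \cite{CSS}, and the references
there.
\item For arbitrary triples, Li, Luo, Song and Zeng \cite{LLSZ} proved the linear
bound $7n-6$. Luo, Song and Zeng \cite{LSZ} improved it to $2n-2$ for $n\geq2$.
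Both results date from November 2026.
\end{itemize}

\subsection{New results}

\begin{mainthm}\label{A}
Let $k$ be any field and let $A_1,A_2,A_3\in\Mat_n(k)$ commute pairwise. Then
\[
\dim_k k[A_1,A_2,A_3]\le n .
\]
\end{mainthm}

We deduce this from a statement that also covers mixed characteristic. For a
discrete valuation ring (DVR) $D$, write $\lambda$ for length over $D$.

\begin{mainthm}\label{B}
Let $D$ be a DVR and $M$ a $D$-module of finite length. Let
$R\subseteq\End_D(M)$ be the $D$-algebra generated by two commuting
endomorphisms. Then $\lambda(R)\le\lambda(M)$.
\end{mainthm}

For one endomorphism this is Wadsworth's form of Gerstenhaber's theorem
\cite{Wad}; see also \cite{Ber}.

The method also gives lower bounds.

\begin{mainthm}\label{C}
Let $S=k[x,y,z]$ and let $M$ be an $S$-module with $\dim_kM=n$. Put
$h_i=\dim_k\Ext^i_S(M,M)$. Then
\[
h_0\ge n,\qquad h_1\ge h_0+2n,\qquad h_2\ge h_3+2n,\qquad h_3\ge n .
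\]
In particular $h_i\ge\binom3i n$. The same inequalities hold for the numbers
$h_i=\dim_k\Tor_i^S(M,M)$.
\end{mainthm}

\begin{maincor}\label{D}
\leavevmode
\begin{enumerate}
\item The common centralizer of three commuting matrices in $\Mat_n(k)$ has
dimension at least $n$. A maximal commutative subalgebra of $\Mat_n(k)$ that is
generated by three elements has dimension exactly $n$.
\item Let $k$ be algebraically closed. At every closed point, the Zariski tangent
space has dimension at least $n^2+2n$ for the scheme of commuting triples of
$n\times n$ matrices, at least $(r+2)n$ for
$\Quot_n(\mathcal O_{\bA^3}^{\oplus r})$, and at least $3n$ for
$\Hilb_n(\bA^3)$. Every generically reduced irreducible component of these
schemes has at least the stated dimension.
\end{enumerate}
\end{maincor}

The numbers in (2) are the dimensions of the principal components. The problem
list \cite[\S2.1]{Jel} asks whether $\Hilb_n(\bA^3)$ has a component of dimension
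less than $3n$. Corollary~\ref{D} excludes generically reduced components of this
kind. We do not exclude generically nonreduced ones.

Finally, Theorem~\ref{A} extends to quantum affine $3$-spaces at roots of unity.

\begin{mainthm}\label{E}
Suppose that $q_{12},q_{13},q_{23}\in k^\times$ generate a finite group of order
$\ell$. If $A_1,A_2,A_3\in\Mat_n(k)$ satisfy $A_iA_j=q_{ij}A_jA_i$ for $i<j$,
then they generate an algebra of dimension at most $\ell n$. If $k$ is infinite
and $\ell$ divides $n$, this bound is attained.
\end{mainthm}

\subsection{The idea of the proof}
Following Wadsworth, we absorb one of the three matrices into a base ring $D$. We
present the module as the cokernel of a square matrix $P$ over $D$, and lift the
other two operators to matrices $X,Y$. The conditions on these data are that
\[
P^{-1}XP,\qquad P^{-1}YP,\qquad P^{-1}[X,Y]
\]
have entries in $D$. Now take $P,X,Y$ to be generic matrices, and let $\cA$ be
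the ring generated by the entries of all six matrices. It is a domain. Modules
from all components of the variety of commuting triples appear as arcs
$\Spec D\to\Spec\cA$.

The inequality $\lambda(R)\le\lambda(M)$ says that certain elements of
$\cA[1/\det P]$ have no pole along the arc. A dimension count
(Theorem~\ref{codim}) shows that $P$ has corank at most one outside a subset of
codimension two in $\Spec\cA$. Where the corank is at most one, $M$ is cyclic and
the inequality is trivial. So the elements in question have no poles on the
normalization of $\Spec\cA$, and hence none along any arc.

Theorems~\ref{A} and~\ref{B} are proved in Sections
\ref{s:ring}--\ref{s:main}. Sections \ref{s:hom} and~\ref{s:q} contain the other
results.

\subsection{Standard facts}
Besides linear algebra and the theorem on the dimension of fibres, the main proof
uses two standard facts of commutative algebra; see \cite{Mat,Stacks}.
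\begin{enumerate}
\item[(F1)] Let $T\supseteq\ZZ$ be a domain that is finitely generated as a ring.
Then the normalization of $T$ is a finite $T$-module,
$\dim T=1+\operatorname{trdeg}_{\mathbb Q}\operatorname{Frac}T$, and
$\dim T/\fq=\dim T-\operatorname{ht}\fq$ for every prime $\fq$ of $T$.
\item[(F2)] A normal Noetherian domain is the intersection of its localizations
at primes of height one, and these localizations are DVRs.
\end{enumerate}
Throughout, $D$ denotes a DVR with fraction field $K$, normalized valuation $\nu$
and uniformizer $\pi$. There is no restriction on its residue field.

\section{The ring of presentations}\label{s:ring}

Fix $d\ge1$. Let $P,X,Y$ be $d\times d$ matrices whose $3d^2$ entries are
independent commuting indeterminates. Put $\delta=\det P$ and
\[
\cB=\ZZ[P_{ij},X_{ij},Y_{ij}][\delta^{-1}].
\]
Define matrices over $\cB$ by
\[
X'=P^{-1}XP,\qquad Y'=P^{-1}YP,\qquad H=P^{-1}(XY-YX).
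\]
Let $\cA\subseteq\cB$ be the subring generated by the entries of $P,X,Y,X',Y',H$.
It is a finitely generated domain with $\cA[\delta^{-1}]=\cB$. By (F1),
\[
\dim\cA=3d^2+1 .
\]
The following identities hold over $\cB$, and therefore over $\cA$:
\begin{gather}
XP=PX',\qquad YP=PY',\label{e:int}\\
[X,Y]=PH,\qquad [X',Y']=HP,\label{e:comm}\\
\det(uI-sX-tY)=\det(uI-sX'-tY').\label{e:char}
\end{gather}
Here $s,t,u$ are new indeterminates. We do not need a complete list of relations
for $\cA$.

The ring $\cA$ has two involutive automorphisms, given entrywise by
\begin{align*}
\sigma&:(P,X,Y,X',Y',H)\longmapsto(P,\,Y,\,X,\,Y',\,X',\,-H),\\
\tau&:(P,X,Y,X',Y',H)\longmapsto
(P^\T,\,X'^{\T},\,Y'^{\T},\,X^\T,\,Y^\T,\,-H^\T).
\end{align*}
In each line the first three components define an endomorphism of $\cB$, and the
last three follow from the definitions of $X',Y',H$.

Let $\cM=\coker(P\colon\cA^d\to\cA^d)$. By \eqref{e:int}, the matrices $X$ and
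$Y$ induce endomorphisms of $\cM$. By \eqref{e:comm}, these endomorphisms
commute. Thus $\cM$ is a module over the polynomial ring $\cA[x,y]$.

\begin{df}
An \emph{arc} is a ring homomorphism $\phi\colon\cA\to D$ to a DVR with
$\phi(\delta)\ne0$. We put $M_\phi=\cM\otimes_{\cA}D=\coker\phi(P)$. The arc is
\emph{cyclic} if $M_\phi$ is a cyclic $D$-module (possibly zero).
\end{df}

An arc extends uniquely to a homomorphism $\phi\colon\cB\to K$. The
$D[x,y]$-module $M_\phi$ satisfies
\begin{equation}\label{e:len}
\lambda(M_\phi)=\nu(\phi(\delta)).
\end{equation}
By Nakayama's lemma, $\phi$ is cyclic if and only if $\phi(P)$ has rank at least
$d-1$ modulo $\pi$.

\begin{lem}\label{l:arcs}
Every $D[x,y]$-module $M$ of finite length over $D$ is isomorphic to $M_\phi$ for
some $d$ and some arc $\phi\colon\cA\to D$.
\end{lem}

\begin{proof}
Choose a surjection $D^d\to M$ with $d\geq 1$. Its kernel is free of rank $d$, so
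it equals $P_0D^d$ for a matrix $P_0$ with $\det P_0\ne0$. Lift $x$ and $y$ to
matrices $X_0,Y_0\in\Mat_d(D)$. They preserve $P_0D^d$, and $[X_0,Y_0]$ maps
$D^d$ into $P_0D^d$. Hence $P_0^{-1}X_0P_0$, $P_0^{-1}Y_0P_0$ and
$P_0^{-1}[X_0,Y_0]$ have entries in $D$. So the homomorphism $\cB\to K$ given by
$(P,X,Y)\mapsto(P_0,X_0,Y_0)$ maps $\cA$ into $D$.
\end{proof}

\section{The dimension count}\label{s:count}

In this section $k$ is an algebraically closed field of any characteristic. A
matrix $\alpha\in\Mat_c(k)$ is \emph{derogatory} if some eigenvalue has at least
two Jordan blocks. Equivalently, its minimal polynomial has degree less than $c$,
or again, it has no cyclic vector.

For $c\geq1$, let $\Sigma_c$ be the set of
$(\alpha_1,\alpha_2,\beta_1,\beta_2)\in\Mat_c(k)^4$ such that
\[
[\alpha_1,\alpha_2]=[\beta_1,\beta_2]=0,\qquad
\det(uI-s\alpha_1-t\alpha_2)=\det(uI-s\beta_1-t\beta_2).
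\]
Let $\Sigma_c'\subseteq\Sigma_c$ be the subset where all four matrices are
derogatory.

\begin{lem}\label{l:sigma}
We have $\dim\Sigma_c\le2c^2$ and $\dim\Sigma'_c\le2c^2-2$.
\end{lem}

\begin{proof}
\emph{Step 1: nilpotent pairs.} This count is well known; compare \cite{Bar}. Let
$N\in\Mat_m(k)$ be nilpotent, $m\geq1$, with $b_j$ Jordan blocks of size $j$. Put
$b=\sum_j b_j$, and let $C$ be the centralizer algebra of $N$. The conjugacy
class of $N$ has dimension $m^2-\dim C$. The quotient of $C$ by its radical is
$\prod_j\Mat_{b_j}(k)$, and an element of $C$ is nilpotent if and only if its
image in this quotient is. The nilpotent matrices have codimension $b_j$ in
$\Mat_{b_j}(k)$, so the nilpotent elements have codimension $b$ in $C$. Thus the
commuting nilpotent pairs whose first member is conjugate to $N$ form a set of
dimension $m^2-b$.

There are finitely many Jordan types. So the commuting nilpotent pairs of size
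$m$ form a set of dimension at most $m^2-1$. Those whose first member is
derogatory form a set of dimension at most $m^2-2$.

\emph{Step 2: pairs with a given joint spectrum.} Fix distinct points
$p_i=(x_i,y_i)\in k^2$ for $1\le i\le r$, and positive integers $c_i$ with sum
$c$. Consider the commuting pairs $(\alpha_1,\alpha_2)$ whose joint eigenvalues
are the $p_i$, with multiplicities $c_i$. Such a pair is given by the
decomposition of $k^c$ into joint generalized eigenspaces, together with a
commuting nilpotent pair on each summand. The decompositions form a variety of
dimension $c^2-\sum c_i^2$. By Step 1, these pairs form a set of dimension at
most
\[
c^2-\sum_i c_i^2+\sum_i(c_i^2-1)=c^2-r .
\]
Suppose that the $x_i$ are distinct and $\alpha_1$ is derogatory. Then $\alpha_1$
is derogatory on one of the summands, and the bound improves to $c^2-r-1$. The
same holds if the $y_i$ are distinct and $\alpha_2$ is derogatory.

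\emph{Step 3: varying the spectrum.} For a pair as in Step 2,
\[
\det(uI-s\alpha_1-t\alpha_2)=\prod_i(u-sx_i-ty_i)^{c_i}.
\]
So at a point of $\Sigma_c$, the pairs $(\alpha_1,\alpha_2)$ and
$(\beta_1,\beta_2)$ have the same joint eigenvalues with the same multiplicities.
There are finitely many choices of $r$ and $(c_1,\dots,c_r)$. Fix one. The points
$p_i$ depend on $2r$ parameters, so this part of $\Sigma_c$ has dimension at most
$2r+2(c^2-r)=2c^2$.

Now consider $\Sigma'_c$. The part where the $x_i$ are distinct, or the $y_i$ are
distinct, has dimension at most $2r+2(c^2-r-1)=2c^2-2$. On the remaining part,
two of the $x_i$ coincide and two of the $y_i$ coincide. There the $p_i$ depend
on at most $2r-2$ parameters, and the dimension is at most
$(2r-2)+2(c^2-r)=2c^2-2$.
\end{proof}

\begin{thm}\label{codim}
Let $Z\subseteq\Spec\cA$ be the closed subset where $P$ has rank at most $d-2$.
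Then $\dim Z\le3d^2-1=\dim\cA-2$.
\end{thm}

\begin{proof}
It suffices to show that every geometric fibre of $Z\to\Spec\ZZ$ has dimension at
most $3d^2-2$. Fix an algebraically closed field $k$ and an integer $c$ with
$2\le c\le d$. Let $Z_c$ be the set of homomorphisms $\psi\colon\cA\to k$ for
which $\psi(P)$ has rank $d-c$. We identify $\psi$ with the values of the six
matrices $P,X,Y,X',Y',H$, which we denote by the same letters. Then $Z_c$ is a
locally closed subset of $\Mat_d(k)^6$. We must show that
$\dim Z_c\le3d^2-2$.

\emph{Coordinates.} The matrices $P$ of rank $d-c$ form a variety of dimension
$d^2-c^2$. Fix one of them and regard it as a map $E'\to E$ between two copies of
$k^d$. Regard $X,Y$ as endomorphisms of $E$, regard $X',Y'$ as endomorphisms of
$E'$, and regard $H$ as a map $E\to E'$. The relations
\eqref{e:int}--\eqref{e:char} are preserved by independent changes of basis in
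$E$ and $E'$. Choose bases, depending only on $P$, in which
\[
P=\begin{pmatrix}I&0\\0&0\end{pmatrix},
\]
with diagonal blocks of sizes $d-c$ and $c$. By \eqref{e:int},
\[
X=\begin{pmatrix}X_{11}&X_{12}\\0&\alpha_1\end{pmatrix},\quad
X'=\begin{pmatrix}X_{11}&0\\X'_{21}&\beta_1\end{pmatrix},\quad
Y=\begin{pmatrix}Y_{11}&Y_{12}\\0&\alpha_2\end{pmatrix},\quad
Y'=\begin{pmatrix}Y_{11}&0\\Y'_{21}&\beta_2\end{pmatrix}.
\]
Here $\alpha_1,\alpha_2$ are the operators induced on $\coker P$, and
$\beta_1,\beta_2$ are those induced on $\ker P$.

The lower right blocks of \eqref{e:comm} give
$[\alpha_1,\alpha_2]=[\beta_1,\beta_2]=0$. The other blocks of \eqref{e:comm}
express $H_{11},H_{12},H_{21}$ in terms of $X,Y,X',Y'$. Cancel the nonzero
polynomial $\det(uI-sX_{11}-tY_{11})$ from both sides of \eqref{e:char}. This
shows that $(\alpha_1,\alpha_2,\beta_1,\beta_2)\in\Sigma_c$.

So a point of $Z_c$ is determined by the following successive choices.
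\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
data & dimension at most\\ \hline
$P$ & $d^2-c^2$\\
$X_{11},X_{12},X'_{21}$ & $d^2-c^2$\\
$Y_{11},Y_{12},Y'_{21}$ & $d^2-c^2$\\
$(\alpha_1,\alpha_2,\beta_1,\beta_2)\in\Sigma_c$ & $2c^2$\\
$H_{22}$ & $c^2$
\end{tabular}
\end{center}
The total is $3d^2$. We save at least two dimensions in each of two cases.

\emph{Case 1: $\alpha_1,\alpha_2,\beta_1,\beta_2$ are all derogatory.} By
Lemma~\ref{l:sigma}, the fourth row contributes at most $2c^2-2$. So this part of
$Z_c$ has dimension at most $3d^2-2$.

\emph{Case 2: one of the four matrices is not derogatory.} The involutions
$\sigma$ and $\tau$ act on $Z_c$. Up to similarity, $\sigma$ interchanges the
indices $1$ and $2$, and $\tau$ replaces $\alpha_i$ by $\beta_i^\T$. So it
suffices to treat the part of $Z_c$ where $\alpha_1$ is not derogatory.

We claim that at each such point $\psi$ there are a polynomial $g\in k[x]$ of
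degree less than $c$ and a map $Q\colon E\to E'$ such that
\begin{equation}\label{e:Q}
Y=g(X)+PQ,\qquad Y'=g(X')+QP,\qquad H=X'Q-QX .
\end{equation}
To prove this, we work with the generic matrices over the local domain
$O=\cA_\fp$, where $\fp=\ker\psi$. Let $\kappa\subseteq k$ be its residue field.
The degree of a minimal polynomial is unchanged by field extension. So $x$ has a
cyclic vector on the $c$-dimensional $\kappa$-space $\cM\otimes_\cA\kappa$. By
Nakayama's lemma, there is $v\in\cM_\fp$ such that $v,xv,\dots,x^{c-1}v$ generate
$\cM_\fp$ over $O$. Write $yv=g(x)v$ with $g\in O[x]$ of degree less than $c$.
Since $x$ and $y$ commute, $y=g(x)$ on all of $\cM_\fp$. Therefore $Y=g(X)+PQ$
for some $Q\in\Mat_d(O)$. The matrix $P$ is invertible over the fraction field of
$O$, and there we compute
\[
Y'=P^{-1}YP=g(X')+QP,\qquad H=P^{-1}[X,PQ]=X'Q-QX .
\]
Thus \eqref{e:Q} holds over $O$. Applying the map $O\to k$ proves the claim.

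Now fix the data in the first four rows of the table. The first equation of
\eqref{e:Q} gives $\alpha_2=g(\alpha_1)$. This determines $g$, because the
minimal polynomial of $\alpha_1$ has degree $c$. The first two equations then
determine $PQ$ and $QP$, that is, the blocks $Q_{11},Q_{12},Q_{21}$. The third
equation gives
\[
H_{22}=\bigl(X'_{21}Q_{12}-Q_{21}X_{12}\bigr)
      +\bigl(\beta_1Q_{22}-Q_{22}\alpha_1\bigr).
\]
So $H_{22}$ lies in a fixed translate of the image of the linear map
\[
L\colon\Mat_c(k)\to\Mat_c(k),\qquad L(W)=\beta_1W-W\alpha_1 .
\]
The matrices $\alpha_1$ and $\beta_1$ have the same characteristic polynomial
$\chi$. The kernel of $L$ consists of the $k[x]$-linear maps from
$(k^c,\alpha_1)\cong k[x]/(\chi)$ to $(k^c,\beta_1)$. Since $\chi(\beta_1)=0$, it
has dimension $c$. Hence the last row of the table contributes at most $c^2-c$.
This part of $Z_c$ therefore has dimension at most $3d^2-c\le3d^2-2$.
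\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s:main}

\begin{prop}[Reduction to cyclic arcs]\label{transfer}
Let $f\in\cB$. Suppose that $\phi(f)\in D$ for every DVR $D$ and every cyclic arc
$\phi\colon\cA\to D$. Then $f$ is integral over $\cA$, and $\phi(f)\in D$ for
every arc $\phi\colon\cA\to D$.
\end{prop}

\begin{proof}
Let $\bar\cA$ be the normalization of $\cA$. It is finite over $\cA$ by (F1). Let
$\fq$ be a prime of $\bar\cA$ of height one, and put $\fp=\fq\cap\cA$. By
finiteness and (F1),
\[
\dim\cA/\fp=\dim\bar\cA/\fq=3d^2 .
\]
By Theorem~\ref{codim}, $\fp\notin Z$. So $P$ has rank at least $d-1$ over the
residue field of $\fq$. Hence the inclusion of $\cA$ in the DVR $\bar\cA_\fq$ is
a cyclic arc, and the hypothesis gives $f\in\bar\cA_\fq$. This holds for every
$\fq$, so $f\in\bar\cA$ by (F2).

Thus $f$ satisfies a monic equation with coefficients in $\cA$. Let
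$\phi\colon\cA\to D$ be any arc, and apply its extension $\cB\to K$ to this
equation. We find that $\phi(f)\in K$ is integral over $D$. So $\phi(f)\in D$.
\end{proof}

\begin{lem}\label{l:minors}
Let $G\in\Mat_e(K)$. Then
\[
\lambda\bigl((D^e+GD^e)/D^e\bigr)=\max_\mu\bigl(-\nu(\mu)\bigr),
\]
where $\mu$ runs over the minors of $G$ of all sizes, including the empty
minor~$1$.
\end{lem}

\begin{proof}
Multiply $G$ on either side by an element of $\mathrm{GL}_e(D)$. This changes
neither the left side nor the $D$-module generated by the minors of any given
size. By the Smith normal form we may therefore assume that
$G=\diag(a_1,\dots,a_e)$. Then both sides equal $\sum_i\max(0,-\nu(a_i))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
For an arc $\phi\colon\cA\to D$, let $R_\phi$ be the image of $D[x,y]$ in
$\End_D(M_\phi)$. By Lemma~\ref{l:arcs}, we must prove
$\lambda(R_\phi)\le\lambda(M_\phi)$ for every $d$ and every arc.

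Identify $d\times d$ matrices with column vectors of length $d^2$. Let $G$ be the
$d^2\times d^2$ matrix over $\cB$ whose columns are
\[
P^{-1}X^iY^j,\qquad 0\le i,j<d .
\]
Let $\phi$ be an arc and put $P_0=\phi(P)$. There are injective $D$-linear maps
\[
\End_D(M_\phi)\hookrightarrow\Hom_D(D^d,M_\phi)
=\frac{\Mat_d(D)}{P_0\Mat_d(D)}
\hookrightarrow\frac{\Mat_d(K)}{\Mat_d(D)} .
\]
The first is composition with the surjection $D^d\to M_\phi$, and the second is
left multiplication by $P_0^{-1}$. Their composite sends $x^iy^j$ to the class of
$\phi(P^{-1}X^iY^j)$. By the Cayley--Hamilton theorem for $\phi(X)$ and
$\phi(Y)$, the elements $x^iy^j$ with $0\le i,j<d$ span $R_\phi$ over $D$. So
Lemma~\ref{l:minors} gives
\[
\lambda(R_\phi)=\max_\mu\bigl(-\nu(\phi(\mu))\bigr),
\]
where $\mu\in\cB$ runs over all minors of $G$. Together with \eqref{e:len}, this
shows that for every arc $\phi$,
\begin{equation}\label{e:key}
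\lambda(R_\phi)\le\lambda(M_\phi)
\quad\Longleftrightarrow\quad
\phi(\delta\mu)\in D\ \text{ for every minor $\mu$ of $G$.}
\end{equation}

If $\phi$ is cyclic, then $R_\phi\subseteq\End_D(M_\phi)\cong M_\phi$, so the
left side of \eqref{e:key} holds. Hence each element $\delta\mu\in\cB$ satisfies
the hypothesis of Proposition~\ref{transfer}. By that proposition, the right side
of \eqref{e:key} holds for every arc. Therefore so does the left side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $M=k^n$, with $x,y,z$ acting as $A_1,A_2,A_3$, and let $R=k[A_1,A_2,A_3]$.
Both $M$ and $R$ have finite length over $k[z]$. So each is the direct sum of its
localizations at the maximal ideals $\fm$ of $k[z]$. Put $D=k[z]_\fm$. Then
$R_\fm$ is the $D$-subalgebra of $\End_D(M_\fm)$ generated by $x$ and $y$. By
Theorem~\ref{B},
\[
\dim_kR=\sum_\fm[k[z]/\fm:k]\,\lambda(R_\fm)
\le\sum_\fm[k[z]/\fm:k]\,\lambda(M_\fm)=n. \qedhere
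\]
\end{proof}

\begin{rem}
For $d=2$ the determinant of the four vectors $I,X,Y,XY$ is $\pm\det[X,Y]$. So
$\delta\det G=\pm\delta^{-1}\det[X,Y]=\pm\det H$, which visibly lies in $\cA$.
\end{rem}

\begin{rem}
Theorem~\ref{B} is false for three endomorphisms. On $M=(D/\pi^2)^2$, of length
$4$, the operators $\pi E_{11},\pi E_{12},\pi E_{21}$ commute and generate an
algebra of length $5$. The step that fails is Theorem~\ref{codim}. A third
operator adds one generic matrix but two more matrices of type $H$, and the count
no longer gives codimension two.
\end{rem}

Part (2) of the next corollary confirms a hope expressed by Bergman
\cite[\S5]{Ber}, apart from the ramified case in mixed characteristic.

\begin{cor}\leavevmode
\begin{enumerate}
\item Two commuting endomorphisms of a finite abelian group generate a ring whose
order divides the order of the group.
\item Let $(R,\fm)$ be a commutative Artinian local ring with
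$\dim_{R/\fm}\fm/\fm^2\le3$. Suppose that $R$ contains a field, or that $R/\fm$
has characteristic $p>0$ and $p\notin\fm^2$. Then every faithful $R$-module has
length at least that of $R$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem~\ref{B} with $D=\ZZ_{(p)}$ to each $p$-primary part. In
(2), Cohen's structure theorem writes $R$ as a quotient of $D[[x,y]]$ for a DVR
$D$ with residue field $R/\fm$. Since $x$ and $y$ are nilpotent in $R$, the ring
$R$ is a quotient of $D[x,y]$. Lengths over $R$ and over $D$ agree, so
Theorem~\ref{B} applies.
\end{proof}

\section{Centralizers and tangent spaces}\label{s:hom}

We first restate Proposition~\ref{transfer} for modules.

\begin{prop}\label{fitting}
Let $\cN$ be a finitely generated $\cA$-module and $e\ge0$ an integer. If the
inequality
\[
\lambda(\cN\otimes_\cA D)\ge e\,\lambda(M_\phi)
\]
holds for all cyclic arcs $\phi\colon\cA\to D$, then it holds for all arcs.
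\end{prop}

\begin{proof}
Choose a presentation $\cA^b\to\cA^a\to\cN\to0$ with $b\ge a$, and let
$f_1,\dots,f_r$ be the $a\times a$ minors of its matrix. For every arc, the Smith
normal form gives $\lambda(\cN\otimes_\cA D)=\min_i\nu(\phi(f_i))$, where both
sides may be infinite. By \eqref{e:len}, the inequality holds for $\phi$ if and
only if $\phi(f_i/\delta^e)\in D$ for all $i$. Now apply
Proposition~\ref{transfer}.
\end{proof}

Next we write down one complex that resolves $M_\phi$ for every arc. Over
$\cA[x,y]$ put
\[
\xi=xI-X,\qquad\eta=yI-Y,\qquad\xi'=xI-X',\qquad\eta'=yI-Y'.
\]
Let $F_0,F_1,F_2,F_3$ be the free $\cA[x,y]$-modules of ranks $d,3d,3d,d$. Define
$\partial_i\colon F_i\to F_{i-1}$ by
\[
\partial_1=\begin{pmatrix}\xi&\eta&P\end{pmatrix},\qquad
\partial_2=\begin{pmatrix}0&P&-\eta\\-P&0&\xi\\\eta'&-\xi'&H\end{pmatrix},\qquad
\partial_3=\begin{pmatrix}\xi'\\\eta'\\P\end{pmatrix}.
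\]
The relations \eqref{e:int} and \eqref{e:comm} say exactly that
$\partial_1\partial_2=0$ and $\partial_2\partial_3=0$.

\begin{lem}\label{l:res}
For every arc $\phi\colon\cA\to D$, the complex $F_\bullet\otimes_\cA D$ is a
free resolution of $M_\phi$ over $D[x,y]$.
\end{lem}

\begin{proof}
We omit $\phi$ from the notation for matrices. Put $\Lambda=D[x,y]^d$ and
$\bar\Lambda=\Lambda/P\Lambda=D[x,y]\otimes_DM_\phi$. The map $P$ is injective on
$\Lambda$. The operators $\xi$ and $\eta$ commute on $\bar\Lambda$. The operator
$\xi$ is monic in $x$, so it is injective with cokernel $D[y]\otimes_DM_\phi$. On
this cokernel $\eta$ is injective with cokernel $M_\phi$. Hence the Koszul
complex
\[
0\to\bar\Lambda\xrightarrow{(-\eta,\ \xi)^\T}\bar\Lambda^2
\xrightarrow{(\xi,\ \eta)}\bar\Lambda
\]
resolves the $D[x,y]$-module $M_\phi$.

There is a surjective map of complexes from $F_\bullet\otimes_\cA D$ to this
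Koszul complex. In degrees $0,1,2$ it is given by
\[
w\mapsto\bar w,\qquad (w_1,w_2,w_3)\mapsto(\bar w_1,\bar w_2),\qquad
(w_1,w_2,w_3)\mapsto\bar w_3 .
\]
It suffices to show that its kernel
\[
0\to\Lambda\xrightarrow{\partial_3}\Lambda\oplus\Lambda\oplus P\Lambda
\xrightarrow{\partial_2}P\Lambda\oplus P\Lambda\oplus\Lambda
\xrightarrow{\partial_1}P\Lambda\to0
\]
is exact. Clearly $\partial_1$ is surjective and $\partial_3$ is injective. From
a cycle $(Pa,Pb,w)$ in degree $1$, subtract $\partial_2(-b,a,0)$. The result is a
cycle $(0,0,w')$, so $Pw'=0$ and $w'=0$. From a cycle $(w_1,w_2,Pa)$ in degree
$2$, subtract $\partial_3a$. The result is a cycle $(w_1',w_2',0)$, so
$Pw_1'=Pw_2'=0$ and $w_1'=w_2'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Consider either of the complexes $\Hom_{\cA[x,y]}(F_\bullet,\cM)$ and
$F_\bullet\otimes_{\cA[x,y]}\cM$. It is a complex of finitely generated
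$\cA$-modules of the form
\[
0\to\cM^d\xrightarrow{\theta_1}\cM^{3d}\xrightarrow{\theta_2}\cM^{3d}
\xrightarrow{\theta_3}\cM^d\to0,
\]
where the $\theta_j$ are matrices over $\cA[x,y]$. Put $\cN_j=\coker\theta_j$.

Let $\phi\colon\cA\to D$ be an arc, put $m=\lambda(M_\phi)$, and tensor this
complex with $D$. By Lemma~\ref{l:res}, the resulting complex computes
$\Ext^\bullet_{D[x,y]}(M_\phi,M_\phi)$ in the first case and
$\Tor_\bullet^{D[x,y]}(M_\phi,M_\phi)$ in the second. Let $e_0,e_1,e_2,e_3$ be
the lengths of its homology modules, from left to right. The Euler characteristic
is zero, so $e_1-e_0=e_2-e_3$. The images of the three differentials have lengths
$dm-e_0$, $\;2dm-(e_1-e_0)$ and $dm-e_3$. Cokernels commute with tensor products,
so
\begin{align*}
\lambda(\cN_1\otimes_\cA D)&=2dm+e_0,\\
\lambda(\cN_2\otimes_\cA D)&=dm+e_1-e_0,\\
\lambda(\cN_3\otimes_\cA D)&=e_3 .
\end{align*}

Suppose that $\phi$ is cyclic. Then $M_\phi\cong D[x,y]/(x-a,\,y-b,\,\pi^m)$ for
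some $a,b\in D$. The Koszul complex on these three elements gives
$(e_0,e_1,e_2,e_3)=(m,3m,3m,m)$. So the three lengths above are $(2d+1)m$,
$(d+2)m$ and $m$. By Proposition~\ref{fitting}, these values are lower bounds for
every arc. Hence every arc satisfies
\[
e_0\ge m,\qquad e_1-e_0=e_2-e_3\ge2m,\qquad e_3\ge m .
\]
These inequalities are unchanged if the indices are reversed, so they apply to
$\Ext$ and $\Tor$ with their usual indexing.

Finally, let $M$ be an $S$-module of dimension $n$. Then $\Ext^i_S(M,M)$ and
$\Tor_i^S(M,M)$ are the direct sums of their localizations at the maximal ideals
$\fm$ of $k[z]$. These localizations are the corresponding modules for $M_\fm$
over $k[z]_\fm[x,y]$. By Lemma~\ref{l:arcs}, the inequalities above apply to each
$M_\fm$. Multiply them by $[k[z]/\fm:k]$ and sum over $\fm$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $M$ be the $S$-module in question and $h_i=\dim_k\Ext^i_S(M,M)$.

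(1) The centralizer is $\End_S(M)$, of dimension $h_0\ge n$. A maximal
commutative subalgebra is its own centralizer. If it has three generators, then
Theorem~\ref{A} gives the opposite inequality.

(2) The tangent space to the Quot scheme at a quotient $M=S^r/L$ is
$\Hom_S(L,M)$. The exact sequence
\[
0\to\End_S(M)\to M^r\to\Hom_S(L,M)\to\Ext^1_S(M,M)\to0
\]
shows that its dimension is $rn+h_1-h_0\ge(r+2)n$. The Hilbert scheme is the case
$r=1$.

For a commuting triple $(A_1,A_2,A_3)$, the groups $\Ext^i_S(M,M)$ are the
cohomology of the Koszul complex of the operators $[A_j,-]$ on $\Mat_n(k)$. The
tangent space to the scheme of commuting triples is the space of $1$-cocycles.
The $1$-coboundaries have dimension $n^2-h_0$. So the tangent space has dimension
$n^2+h_1-h_0\ge n^2+2n$.

A generically reduced component contains a smooth point of the scheme. Its
dimension equals that of the tangent space at this point.
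\end{proof}

\section{$q$-commuting triples}\label{s:q}

We use the standard device of twisting by clock and shift matrices.

\begin{proof}[Proof of Theorem~\ref{E}]
A finite subgroup of $k^\times$ is cyclic. So $q_{ij}=\zeta^{a_{ij}}$ for a
primitive $\ell$-th root of unity $\zeta\in k$ and integers $a_{ij}$ with
$\gcd(a_{12},a_{13},a_{23},\ell)=1$. Every vector in $\ZZ^3$ is the cross product
of two integer vectors, since a primitive vector is the cross product of a
suitably ordered basis of its orthogonal lattice. Hence there are $r,s\in\ZZ^3$
with
\[
r_is_j-r_js_i=-a_{ij}\qquad(i<j).
\]
Let $U=\diag(1,\zeta,\dots,\zeta^{\ell-1})$, and let $V$ be the cyclic
permutation matrix with $UV=\zeta VU$. The products $U^aV^b$, for
$(a,b)\in(\ZZ/\ell)^2$, form a basis of $\Mat_\ell(k)$. Put
$W_i=U^{r_i}V^{s_i}$. Then
\[
W_iW_j=\zeta^{r_is_j-r_js_i}W_jW_i=q_{ij}^{-1}W_jW_i\qquad(i<j).
\]
So the three matrices $A_i\otimes W_i$, of size $\ell n$, commute. By
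Theorem~\ref{A}, the algebra $\widetilde R$ that they generate has dimension at
most $\ell n$.

For $(a,b)\in(\ZZ/\ell)^2$, let $R_{a,b}$ be the span of the monomials
$A_1^{m_1}A_2^{m_2}A_3^{m_3}$ with $\sum m_ir_i\equiv a$ and
$\sum m_is_i\equiv b$ modulo $\ell$. The algebra generated by the $A_i$ is
$R=\sum_{a,b} R_{a,b}$, while
$\widetilde R=\bigoplus_{a,b}R_{a,b}\otimes U^aV^b$. Therefore
\[
\dim R\le\sum_{a,b}\dim R_{a,b}=\dim\widetilde R\le\ell n .
\]

It remains to show that the bound is attained. By the gcd condition, the vectors
$(r_i,s_i)$ generate $(\ZZ/\ell)^2$. So the transposes $W_i^\T$ generate
$\Mat_\ell(k)$, and they satisfy $W_i^\T W_j^\T=q_{ij}W_j^\T W_i^\T$. Let
$n=\ell m$. Choose $t_1,\dots,t_m\in k^\times$ with distinct $\ell$-th powers,
and let $(A_1,A_2,A_3)$ be the direct sum of the triples
$(t_jW_1^\T,W_2^\T,W_3^\T)$. Then $A_1^\ell$ acts on the $m$ summands by distinct
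scalars. So the algebra generated is $\Mat_\ell(k)^m$, of dimension $\ell n$.
\end{proof}

\begin{rem}
There is no linear bound if some parameter $q$ is not a root of unity. The matrix
$A=\diag(1,q^{-1},\dots,q^{1-n})$ and the nilpotent Jordan block $B$ satisfy
$AB=qBA$. They generate the algebra of all upper triangular matrices, of
dimension $n(n+1)/2$. This pair lies on one of the components described in
\cite{CL}.
\end{rem}

\end{document}
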